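\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}

\newcommand{\p}[1]{\medskip\noindent{\bfseries #1.}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\BS}{\operatorname{BS}}
\newcommand{\BG}{\operatorname{BG}}

\title[The Diophantine problem for free-by-cyclic groups]{The Diophantine problem for free-by-cyclic groups and one-relator groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the solvability of finite systems of equations is decidable in every free-by-cyclic group $F_n\rtimes\Z$. We also prove that it is undecidable in the Baumslag--Gersten group, which is a one-relator group.
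\end{abstract}

\maketitle

\section{Introduction}

Let $\psi$ be an injective endomorphism of a free group $F$ of finite rank. Its mapping torus is the group
\[
M_\psi:=\langle F,t\mid txt^{-1}=\psi(x)\text{ for }x\in F\rangle ,
\]
which is called \emph{free-by-cyclic} when $\psi$ is an automorphism. The classical algorithmic questions about $\psi$ concern particular equations in $M_\psi$. The fixed points of $\psi$ are the solutions in $F$ of $xt=tx$, and twisted conjugacy of $u,v\in F$ is the equation $x(t^{-1}v)x^{-1}=t^{-1}u$. For automorphisms, twisted conjugacy was decided by Bogopolski, Martino, Maslakova and Ventura \cite{BMMV}. For endomorphisms, Ciobanu and Logan \cite{CL} computed fixed subgroups in rank two, Mutanguha \cite{Mut22} did so in every rank, and Logan \cite{Log} solved the conjugacy problem in $M_\psi$.

These results each treat one shape of equation. The \emph{Diophantine problem} for a group $G$ asks for a single algorithm which decides whether an arbitrary finite system of equations, with constants in $G$, has a solution in $G$.

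\begin{question}[see \cite{GL,CGL}]\label{q:main}
Is the Diophantine problem decidable in every free-by-cyclic group?
\end{question}

The answer is known to be positive when the group is hyperbolic \cite{RS}, is hyperbolic relative to virtually abelian subgroups \cite{Dah}, or has non-trivial centre \cite{Lia}. However, Ciobanu, Gray and Levine \cite{CGL} record that it is unknown even for the automorphism $a\mapsto ab$, $b\mapsto b$ of $F(a,b)$. They show that in this group the problem is undecidable once constraints on the abelianisation are allowed. Our main result answers Question \ref{q:main}.

\begin{thmletter}\label{thm:A}
Let $\phi$ be an automorphism of a free group of finite rank. Then the Diophantine problem for $M_\phi$ is decidable.
\end{thmletter}

For instance, this applies to the group of every fibred knot.

\p{Unknown exponents}
Call $\phi\in\aut(F)$ \emph{polynomially growing} if, for each $u\in F$, the cyclically reduced length of $\phi^k(u)$ is bounded by a polynomial in $k\geq0$. Known results on relatively hyperbolic groups reduce Theorem \ref{thm:A} to this case. Here $M_\phi$ has a hierarchy of splittings over cyclic subgroups, and an induction along the hierarchy forces one to allow terms $w^n$ in which the integer $n$ is unknown. (Such a term also occurs in the key equation of \cite{CL}.) We therefore prove a stronger statement, whose terminology is defined in Section \ref{sec:prelim}.

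\begin{thmletter}\label{thm:B}
Let $\phi\in\aut(F)$ be polynomially growing and let $\Omega\subset M_\phi$ be finite. There is an algorithm which takes a finite system of equations over $M_\phi$, possibly involving powers $w^{n_j}$ with $w\in\Omega$, and returns a Presburger formula for the set of exponents $(n_1,\dots,n_l)\in\Z^l$ for which the system has a solution.
\end{thmletter}

\p{One-relator groups}
It is a long-standing question whether every one-relator group has decidable Diophantine problem. See \cite{NB} for positive results, and see Gray and Levine \cite{GL} for undecidability in several generalisations of one-relator groups. Unknown exponents also lead to an answer to this question, which is negative.

\begin{thmletter}\label{thm:C}
The Diophantine problem is undecidable in the Baumslag--Gersten group
\[
\BG=\langle a,s\mid (sas^{-1})\,a\,(sas^{-1})^{-1}=a^2\rangle .
\]
\end{thmletter}

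The group $\BG$ is an HNN-extension, over cyclic subgroups, of the mapping torus $\BS(1,2)$ of $a\mapsto a^2$. Systems with unknown exponents are known to be undecidable in $\BS(1,2)$ \cite{GLZ}, and our observation is that in $\BG$ they can be expressed by ordinary equations.

\p{Scope of the results}
The algorithms in Theorems \ref{thm:A} and \ref{thm:B} depend on the group, and we do not treat inequations. Nor do we settle the Diophantine problem for $M_\psi$ when $\psi$ is not surjective. It is decidable if $M_\psi$ has no Baumslag--Solitar subgroup, by \cite{Mut21} and \cite{RS}, but this class of mapping tori also includes $\BS(1,2)$, where the conclusion of Theorem \ref{thm:B} is false.

\p{Related methods}
Lifting a triangular system to a freer group, with a bounded error in each triangle, is the method of Rips and Sela \cite{RS}. Keeping only finitely many letters of an infinite alphabet is how Diekert and Lohrey \cite{DL} handle free products, and separating off a central subgroup is as in Liang \cite{Lia}. The combination theorems of Lohrey and S\'enizergues \cite{LS} concern splittings over finite subgroups. In our splittings an infinite edge group can fix an unbounded subtree, and an unknown power can have unbounded length in the tree. We deal with the first difficulty by lifting to groups in which some letters commute with a power of the edge generator, and with the second by treating a long segment of an axis as one letter.

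\p{Outline of the paper}
Section \ref{sec:BG} proves Theorem \ref{thm:C} and is independent of the rest. Section \ref{sec:prelim} fixes terminology and states the results we quote. Section \ref{sec:model} solves equations in a family of ``model groups''. In Section \ref{sec:paths} we construct paths in a Bass--Serre tree whose triangles have bounded area. In Section \ref{sec:lifting} we use these paths to reduce a system over $M_\phi$ to systems over vertex groups and model groups. Theorems \ref{thm:A} and \ref{thm:B} are deduced in Section \ref{sec:proofs}.

\section{Undecidability in a one-relator group}\label{sec:BG}

Put $t=sas^{-1}$. Then $\BG$ is the HNN-extension of $H=\langle a,t\mid tat^{-1}=a^2\rangle$ with stable letter $s$ and associated subgroups $\langle a\rangle$ and $\langle t\rangle$. We have $H=A\rtimes\langle t\rangle$, where $A=\{a^r\mid r\in\Z[1/2]\}$. In $H$ the centraliser of $a$ is $A$, and the centraliser of $t^m$ is $\langle t\rangle$ for every $m\neq0$.

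\begin{lemma}\label{lem:defZ}
The centraliser of $a$ in $\BG$ is $A$. An element $x\in\BG$ lies in $\langle a\rangle$ if and only if both $x$ and $(sxs^{-1})a(sxs^{-1})^{-1}$ commute with $a$.
\end{lemma}

\begin{proof}
Let $g=h_0s^{\epsilon_1}h_1\cdots s^{\epsilon_n}h_n$ be reduced, with $n\geq1$, and suppose that $gag^{-1}=a$. By Britton's lemma this word has a pinch in the middle. As $h_nah_n^{-1}\in A\setminus\{1\}$, we must have $\epsilon_n=1$ and $sh_nah_n^{-1}s^{-1}=t^m$ with $m\neq0$. The element $h_{n-1}t^mh_{n-1}^{-1}$ is not in $A$. Hence $n\geq2$, and a second pinch gives $\epsilon_{n-1}=-1$ and $h_{n-1}t^mh_{n-1}^{-1}\in\langle t\rangle$. Then $h_{n-1}$ centralises $t^m$, so $h_{n-1}\in\langle t\rangle$ and $g$ was not reduced. Thus the centraliser of $a$ lies in $H$, and so it equals $A$.

Now let $x=a^r\in A$. If $r\in\Z$ then $sxs^{-1}=t^r$, which normalises $A$. If $r\notin\Z$ then the word $sa^rs^{-1}asa^{-r}s^{-1}$ is reduced, so it does not represent an element of $A$.
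\end{proof}

The arithmetic in the next proof goes back to Pheidas \cite{Phe} and to B\"uchi and Senger \cite{BSe}.

\begin{proof}[Proof of Theorem \ref{thm:C}]
Represent an integer $m$ by $a^m$. By Lemma \ref{lem:defZ}, equations over $\BG$ can force an unknown to represent an integer. They express addition, and they express the relation $y=2^kx$ between integers by
\[
(sa^ks^{-1})\,a^x\,(sa^ks^{-1})^{-1}=a^y .
\]
They also express $k\geq0$, which holds exactly when $y=2^k\cdot1$ for some integer $y$.

Let $x,y,z\geq0$. We claim that $z=xy$ if and only if there are integers $k>x+y+z$, $l\geq0$ and $q,r,q',r'$ such that
\begin{align*}
(2^k-1)q&=2^l-1, & q&=y+(2^k-1)q',\\
(2^k-1)r&=(2^l-1)x, & r&=z+(2^k-1)r'.
\end{align*}
These conditions give $r=qx$, and hence $z\equiv xy\pmod{2^k-1}$. Both $z$ and $xy$ lie in $[0,2^k-1)$, so they are equal. Conversely, if $z=xy$ then take any $k>x+y+z$ and put $l=ky$, $q=\sum_{i=0}^{y-1}2^{ki}$ and $r=qx$. Since $q\equiv y\pmod{2^k-1}$, suitable $q'$ and $r'$ exist.

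Therefore every system of polynomial equations over the natural numbers translates effectively into a system of equations over $\BG$ which is solvable if and only if the original one is. The result follows from the undecidability of Hilbert's tenth problem \cite{Mat}.
\end{proof}

\section{Preliminaries on systems of equations}\label{sec:prelim}

Groups in which we solve equations come with a finite generating set, and constants are given as words. A \emph{Presburger set} is a subset of $\Z^l$ which is first-order definable in $(\Z,+,<)$. These sets are effectively closed under union, intersection and projection, and their emptiness is decidable.

\begin{definition}
An \emph{exponential system} over $G$ has group unknowns $x_1,\dots,x_k$ and integer unknowns $n_1,\dots,n_l$. It consists of finitely many equations in the $x_i$ with constants in $G$, and finitely many conditions $x_i=w^{n_j}$, where $w\in G$ is called a \emph{base}. Its \emph{exponent set} is the set of those $(n_1,\dots,n_l)\in\Z^l$ which extend to a solution.

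The group $G$ is \emph{semilinear} if, for each finite $\Omega\subset G$, there is an algorithm which takes an exponential system with bases in $\Omega$ and returns a Presburger formula for its exponent set.
\end{definition}

Theorem \ref{thm:B} says that $M_\phi$ is semilinear when $\phi$ is polynomially growing. Taking $l=0$ shows that semilinear groups have decidable Diophantine problem. If systems over several groups share integer unknowns but no group unknowns, then their joint exponent set is the intersection of the individual ones.

After adding unknowns, we may assume that a system is \emph{triangular}, meaning that each of its conditions has one of the forms
\[
xx'=x'',\qquad x=g\ \text{ with $g$ a generator},\qquad x=w^{n}.
\]

\p{Results from the literature}
We use the following four theorems. The first is due to Makanin \cite{Mak} for free groups without constraints.

\begin{theorem}[Dahmani and Guirardel \cite{DG}]\label{thm:DG}
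There is an algorithm which takes a finite presentation of a virtually free group, a finite system of equations over it, and a rational subset for each unknown, and decides whether there is a solution with each unknown in its subset.
\end{theorem}

\begin{theorem}[Dahmani \cite{Dah}]\label{thm:Dah}
Let $G$ be a finitely generated torsion-free group which is hyperbolic relative to finitely many subgroups. If each of these subgroups has decidable Diophantine problem, then so does $G$.
\end{theorem}

\begin{theorem}[Gautero and Lustig \cite{GaL}, Ghosh \cite{Gho}, Dahmani and Li \cite{DaL}]\label{thm:RH}
For every $\phi\in\aut(F)$, the group $M_\phi$ is hyperbolic relative to a finite, possibly empty, family of subgroups, each isomorphic to the mapping torus of a polynomially growing automorphism of a free group of finite rank.
\end{theorem}

\begin{theorem}[Gaboriau, Jaeger, Levitt and Lustig {\cite[Theorem II.1]{GJLL}}]\label{thm:GJLL}
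Let $F$ have rank at least two and let $\phi\in\aut(F)$. There is a non-trivial minimal isometric action of $F$ on an $\mathbb R$-tree $T$ with trivial arc stabilisers, and a homothety $h$ of $T$ of ratio $\lambda\geq1$, such that $hx=\phi(x)h$ for all $x\in F$. If $\lambda=1$ then $T$ may be taken to be simplicial.
\end{theorem}

\p{Two elementary facts}
For $\phi\in\aut(F)$, let $\deg\colon M_\phi\to\Z$ be the homomorphism with kernel $F$ and $\deg(t)=1$. Note that $M_\phi$ is torsion-free.

\begin{lemma}\label{lem:base}
The groups $\Z$ and $\Z^2$ and the Klein bottle group are semilinear.
\end{lemma}

\begin{proof}
Write the elements in the form $a^it^j$, where $tat^{-1}=a^{\pm1}$ (and $i=0$ in the case of $\Z$). Once parities are fixed, both multiplication and the map $n\mapsto w^n$, for a fixed $w$, are affine in these coordinates. So the whole system is a Presburger formula.
\end{proof}

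\begin{lemma}\label{lem:period}
Let $\phi\in\aut(F)$ and $z\in M_\phi\setminus\{1\}$. There is $N\geq1$ such that every element which commutes with a non-trivial power of $z$ commutes with $z^N$.
\end{lemma}

\begin{proof}
The centralisers $C_k$ of $z^{k!}$ form an ascending chain. Each $C_k\cap F$ is the fixed subgroup of an automorphism of $F$, so its rank is at most that of $F$ \cite{BH}. Ascending chains of subgroups of bounded rank in a free group stabilise \cite{Tak}, and the chain $\deg(C_k)\leq\Z$ stabilises too. Hence the chain $C_k$ stabilises.
\end{proof}

\section{Equations in model groups}\label{sec:model}

A \emph{model group} is a group $\Lambda$ given by generators $\zeta,y_1,\dots,y_k$ and, for each $i$, a relation of one of the following \emph{types}, where $a\geq1$:
\begin{center}
\begin{tabular}{llcll}
(I) & $y_i=1$, &\qquad& (III$_a$) & $\zeta^ay_i=y_i\zeta^a$,\\
(II) & no relation, && (IV$_a$) & $y_i^2=\zeta^a$.
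\end{tabular}
\end{center}

\begin{proposition}\label{prop:model}
There is an algorithm which takes a model group $\Lambda$, and an exponential system over $\Lambda$ whose only base is $\zeta$, and returns a Presburger formula for the exponent set.
\end{proposition}

\begin{proof}
Delete the generators of type (I). Then $\Lambda=C*F(Y)$, where $Y$ is the set of generators of type (II), and $C$ is the model group on the remaining generators. The group $C$ is the fundamental group of a graph of infinite cyclic groups, so it is torsion-free.

\smallskip\noindent\emph{Systems over $C$.}
Let $N$ be a common multiple of the integers $a$ in the presentation. Then $\zeta^N$ is central in $C$. The quotient $Q=C/\langle\zeta^N\rangle$ is the fundamental group of a finite graph of finite groups, so it is virtually free. Define $d\colon C\to\Z$ by $d(\zeta)=2$, by $d(y_i)=0$ in type (III$_a$), and by $d(y_i)=a$ in type (IV$_a$). This induces $\bar d\colon Q\to\Z/2N$, and $x\mapsto(\bar x,d(x))$ is an isomorphism from $C$ onto
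\[
\{(q,m)\in Q\times\Z\mid \bar d(q)\equiv m\bmod 2N\}.
\]
Fix the residues modulo $2N$ of all the integers $d(x_i)$ and $n_j$. The system then separates into two independent parts. One is a system of linear equations and congruences in the $d(x_i)$ and $n_j$. The other is a system of equations over $Q$ in which each unknown lies in a given coset of $\ker\bar d$; here a condition $x_i=\zeta^{n_j}$ contributes an equation with constant right-hand side. Theorem \ref{thm:DG} decides the second part. The exponent set is the union, over the residues for which the second part is solvable, of the Presburger sets defined by the first.

\smallskip\noindent\emph{Systems over $\Lambda$.}
Let $\Phi$ be the group generated by $Y$ and symbols $[c]$, for $c\in C$, subject to $[1]=1$ and $[c^{-1}]=[c]^{-1}$. It is free, as $C$ is torsion-free. For $g\in\Lambda$, let $\sigma(g)\in\Phi$ be obtained from the normal form of $g$ by replacing each syllable $c\in C$ with $[c]$. When two normal forms are multiplied, some syllables cancel and then at most one pair of $C$-syllables merges. So for all $g,g'\in\Lambda$ there are $c,c'\in C$ and $v\in\Phi$ with
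\begin{equation}\label{eq:freeprod}
\sigma(g)\sigma(g')\sigma(gg')^{-1}=v\,[c][c'][cc']^{-1}v^{-1}.
\end{equation}

Take a triangular system. For each equation $xx'=x''$ introduce three unknowns $c,c',c''$ in $C$, with the condition $cc'=c''$. For each condition $x=g$ with $g$ a generator of $C$, or $x=\zeta^n$, introduce one unknown $c$ in $C$, with the condition $c=g$ or $c=\zeta^n$. Suppose that there are $M$ new unknowns in total. Take new symbols $f_1,\dots,f_M$, and choose for each new unknown $c$ a word $e(c)\in\{1,f_1^{\pm1},\dots,f_M^{\pm1}\}$. Each of these finitely many choices determines two systems.
\begin{enumerate}[label=(\alph*)]
\item A system over $C$. It consists of the conditions just listed and the equations $c=e(c)$, in which the $f_i$ are regarded as unknowns.
\item A system over the free group on $Y\sqcup\{f_1,\dots,f_M\}$, in which the $f_i$ are constants. It has an unknown $\hat x$ for each $x$. An equation $xx'=x''$ contributes
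$\hat x\hat x'(\hat x'')^{-1}=v\,e(c)e(c')e(c'')^{-1}v^{-1}$,
with a new unknown $v$. A condition $x=y\in Y$ contributes $\hat x=y$. Every other condition contributes $\hat x=e(c)$.
\end{enumerate}

A solution of (a) defines a homomorphism from this free group to $\Lambda$, which sends any solution of (b) to a solution of the original system with the same exponents. Conversely, take a solution of the original system, and give the new unknowns the values provided by \eqref{eq:freeprod} and by their conditions. Name the non-trivial values which occur $f_1^{\pm1},f_2^{\pm1},\dots$, using one symbol for each pair $\{c,c^{-1}\}$. This gives a choice and a solution of (a). Map $\Phi$ to the free group in (b) by fixing $Y$, sending each named $[c]$ to its name, and sending all other $[c]$ to $1$. The images of the $\sigma(x)$ and of the conjugators $v$ solve (b).

Thus the exponent set is the union of the exponent sets of the systems (a), over those choices for which (b) is solvable. The latter is decidable by Theorem \ref{thm:DG}.
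\end{proof}

\section{Paths in the Bass--Serre tree}\label{sec:paths}

Throughout Sections \ref{sec:paths} and \ref{sec:lifting} we make the following assumption.
\begin{enumerate}[label=$(\star)$]
\item The group $G=M_\phi$, where $\phi\in\aut(F)$, acts on a simplicial tree $T$ without inversions and transitively on the unoriented edges. The subgroup $F$ acts freely on these edges, with finitely many orbits.
\end{enumerate}
Fix an edge $o$. Its stabiliser is non-trivial and meets $F$ trivially, so it is an infinite cyclic group $\langle z\rangle$ with $\deg(z)\neq0$.

Fix also a finite set of bases $\Omega\subset G$. By an \emph{axis} we mean a $G$-translate of the axis of an element of $\Omega$ which acts hyperbolically on $T$.

\begin{lemma}\label{lem:axes}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item There is $D\geq1$ such that distinct axes have fewer than $D$ edges in common.
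\item The stabiliser of an axis $A$ has finitely many orbits of edges in $A$. It is isomorphic to $\Z$, to $\Z^2$ or to the Klein bottle group.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be the largest translation length of an element of $\Omega$, and put $D=2L+1$. Suppose that the axes of two conjugates $g,h$ of elements of $\Omega$ share $D$ edges. After inverting $h$ if necessary, $g$ and $h$ translate the common segment in the same direction. Then $gh$ and $hg$ agree on its first edge. So $(hg)^{-1}gh$ is an element of $F$ fixing an edge, and is therefore trivial. Commuting hyperbolic elements have the same axis, which proves (i).

The stabiliser $P$ of $A$ contains a non-trivial translation of $A$, so it has finitely many orbits of edges in $A$. The torsion-free group $P\cap F$ acts faithfully on the line $A$, so it is trivial or infinite cyclic. As $P/(P\cap F)$ embeds in $\Z$ and $P\neq1$, (ii) follows.
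\end{proof}

\p{Blocks and moves}
A \emph{block} is either a \emph{star}, that is, the set of edges at a vertex of $T$, or the set of edges of an axis. A \emph{step} is a triple $(B,a,b)$, where $B$ is a block and $a,b\in B$. It goes from $a$ to $b$, and its \emph{reverse} is $(B,b,a)$. A \emph{path} is a finite sequence of steps, each beginning where the previous one ends. There is an empty path at each edge. We consider two \emph{moves} on paths, and their inverses:
\begin{enumerate}[label=(M\arabic*)]
\item replace consecutive steps $(B,a,b),(B,b,c)$ with $(B,a,c)$;
\item replace $(A,a,b)$ with $(B,a,b)$, where $a,b$ are consecutive edges of the axis $A$ and $B$ is the star of their common vertex.
\end{enumerate}
Inserting or deleting a step $(B,a,a)$, or a step followed by its reverse, is called a \emph{free} change. Two paths are \emph{$k$-close} if they differ by at most $k$ moves and any number of free changes.

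\p{Preferred paths}
For edges $a$ and $b$, let $a=a_0,a_1,\dots,a_m=b$ be the edges of the geodesic segment of $T$ which starts with $a$ and ends with $b$. Call an index $i$ \emph{deep} if $D\leq i\leq m-D$ and the edges $a_{i-D},\dots,a_{i+D}$ lie on one axis. By Lemma \ref{lem:axes} this axis is unique, and it is the same for consecutive deep indices.

For a set $I$ of deep indices, let $\gamma_I$ be the path which visits the edges $a_i$ with $i\notin I$, in order. It passes from $a_i$ to $a_{i+1}$ by a step in a star when $i,i+1\notin I$. It crosses each maximal run of consecutive elements of $I$ by a single step in the corresponding axis. The \emph{preferred path} $\gamma(a,b)$ is $\gamma_I$ with $I$ the set of all deep indices. Clearly $\gamma(ga,gb)=g\gamma(a,b)$ for $g\in G$, and $\gamma(b,a)$ is the reverse of $\gamma(a,b)$.

\begin{lemma}\label{lem:thin}
Put $K=37D$.
\begin{enumerate}[label=(\roman*)]
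\item For all edges $a,b,c$, the paths $\gamma(a,b)\gamma(b,c)$ and $\gamma(a,c)$ are $K$-close.
\item If $a$ and $b$ lie in a block $B$, then $\gamma(a,b)$ is $K$-close to the step $(B,a,b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Removing one index from $I$ changes $\gamma_I$ by one move (M1) and at most two moves (M2). The concatenation $\gamma(a,a_i)\gamma(a_i,b)$ is $\gamma_{I'}$, where $I'$ consists of the deep indices $j$ with $|j-i|\geq D$. So it is $6D$-close to $\gamma(a,b)$. We call this \emph{cutting} at $a_i$.

If one of $a,b,c$ lies on the segment joining the other two, then (i) follows from one cut and free changes. Otherwise the midpoints of $a,b,c$ span a tripod whose centre is a vertex. Let $B$ be its star, and let $a',b',c'\in B$ be the edges leading towards $a,b,c$. After two cuts, $\gamma(a,b)$ becomes $\gamma(a,a')\,(B,a',b')\,\gamma(b',b)$, and similarly for the other two sides. Cancel $\gamma(b',b)\gamma(b,b')$ and apply (M1) in $B$. We have used at most $36D+1$ moves, which proves (i).

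Part (ii) is clear if $B$ is a star. If $B$ is an axis, then all indices from $D$ to $m-D$ are deep, with axis $B$. So $\gamma(a,b)$ has fewer than $2D$ steps. Convert its steps in stars to steps in $B$ using (M2), and then merge all the steps using (M1).
\end{proof}

\section{From vertex groups to the mapping torus}\label{sec:lifting}

This section proves the inductive step.

\begin{proposition}\label{prop:step}
Assume $(\star)$. If the vertex stabilisers of $T$ are semilinear, then $G$ is semilinear.
\end{proposition}

There are finitely many orbits of blocks. Choose representatives $B_\mu$, each containing $o$, and let $P_\mu$ be the stabiliser of $B_\mu$. Each $P_\mu$ is semilinear, by hypothesis or by Lemmas \ref{lem:axes} and \ref{lem:base}. It has finitely many orbits in $B_\mu$. Choose a finite set $S_\mu\subset G$, containing $1$, such that the edges $so$ with $s\in S_\mu$ represent each of these orbits exactly once. For $s\in S_\mu$, define $\kappa(\mu,s)\geq0$ by
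\[
P_\mu\cap s\langle z\rangle s^{-1}=\langle u_{\mu,s}\rangle,\qquad u_{\mu,s}:=sz^{\kappa(\mu,s)}s^{-1}.
\]
Let $N$ be as in Lemma \ref{lem:period}, and enlarge it to a multiple of every non-zero $\kappa(\mu,s)$.

Every base stabilises a block. Replacing a base by a conjugate does not change the axes, and it changes a system only by constants. So we may assume that each $w\in\Omega$ lies in some $P_\mu$.

\subsection{Letters}
A \emph{letter} is a pair $\ell=(B,g)$, where $g\in G$ and $B$ is a block containing $o$ and $go$. Its \emph{value} is $g$. Define
\[
z\ell=(zB,zg),\qquad \ell z=(B,gz),\qquad \ell^{-1}=(g^{-1}B,g^{-1}).
\]
These operations satisfy $(z^m\ell z^{m'})^{-1}=z^{-m'}\ell^{-1}z^{-m}$, so they define an action of $W=\Z^2\rtimes\Z/2$ on the set of letters. The same group acts on any model group, by inversion and by left and right multiplication by $\zeta$.

For $s,s'\in S_\mu$ and $p\in P_\mu$, put
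\[
\ell(\mu;s,p,s'):=(s^{-1}B_\mu,\ s^{-1}ps').
\]
The inverse of this letter is $\ell(\mu;s',p^{-1},s)$. The next lemma shows that relations between letters can be checked inside the groups $P_\mu$.

\begin{lemma}\label{lem:codes}
Every letter has the form $z^m\ell(\mu;s,p,s')z^{m'}$. Moreover,
\[
z^m\,\ell(\mu;s,p,s')\,z^{m'}=\ell(\nu;r,q,r')
\]
if and only if $(\nu,r,r')=(\mu,s,s')$ and there are integers $k,k'$ with
\[
m=\kappa(\mu,s)k,\qquad m'=\kappa(\mu,s')k',\qquad q=u_{\mu,s}^{k}\,p\,u_{\mu,s'}^{k'}.
\]
\end{lemma}

\begin{proof}
Given $(B,g)$, write $B=hB_\mu$, $o=hp_1so$ and $go=hp_2s'o$, with $p_1,p_2\in P_\mu$. Then $hp_1s=z^m$ and $g=hp_2s'z^{m'}$ for some $m,m'$. Hence $(B,g)=z^m\ell(\mu;s,p_1^{-1}p_2,s')z^{m'}$.

Suppose that the two displayed letters are equal. Comparing their blocks gives $\nu=\mu$ and $rz^ms^{-1}\in P_\mu$. This element sends $so$ to $ro$. So $r=s$, and $m=\kappa(\mu,s)k$ for some $k$. Comparing their values now gives $u_{\mu,s}^kps'z^{m'}=qr'$. Therefore $r'=s'$ and $s'z^{m'}(s')^{-1}\in P_\mu$, and the remaining conditions follow. The converse is a direct substitution.
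\end{proof}

To each type of relation in a model group we associate a condition on a letter $\lambda$:
\begin{center}
\begin{tabular}{llcll}
(I) & $\lambda$ has value $1$, &\qquad& (III$_a$) & $z^a\lambda=\lambda z^a$,\\
(II) & no condition, && (IV$_a$) & $\lambda=\lambda^{-1}z^a$.
\end{tabular}
\end{center}
If $\lambda$ satisfies one of these conditions, then its value and $z$ satisfy the corresponding relation in $G$.

\begin{lemma}\label{lem:types}
To each $W$-orbit of letters one can assign a type, with $a$ dividing $N$ where relevant, and a representative $\lambda$, such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item The letter $\lambda$ satisfies the condition of that type. Every orbit which contains a letter of value $1$ has type \textup{(I)}.
\item The stabiliser of $\lambda$ in $W$ fixes every generator of that type in every model group.
\end{enumerate}
\end{lemma}

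\begin{proof}
Let $\ell=(B,g)$. If $go=o$ then the orbit contains $\lambda=(B,1)$, and we assign type (I). An element of $W$ fixing $\lambda$ has the form $x\mapsto z^mx^{\pm1}z^{-m}$, so it fixes the identity element of a model group.

Suppose that $go\neq o$, and let $H_0$ be the subgroup of $G$ preserving each of $B$, $o$ and $go$. Then $H_0=\langle z^a\rangle$ for some $a\geq0$. As $\deg(z)\neq0$, an identity $z^mg=gz^{m'}$ forces $m=m'$. So the stabiliser of $\ell$ in $\Z^2\leq W$ is generated by $x\mapsto z^{-a}xz^a$. If $a>0$, then $z^a$ commutes with $g$, and hence so does $z^N$. By Lemma \ref{lem:codes} we have $B=z^ms^{-1}B_\mu$ for some $m,\mu,s$. The stabiliser of $B$ in $\langle z\rangle$ is then $\langle z^{\kappa(\mu,s)}\rangle$, which contains $z^a$, so $z^N$ preserves $B$. Thus $a$ divides $N$.

If the stabiliser of $\ell$ in $W$ lies in $\Z^2$, take $\lambda=\ell$. Assign type (II) if $a=0$, and type (III$_a$) if $a>0$.

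Otherwise $\ell^{-1}=z^m\ell z^{m'}$ for some $m,m'$. Then $gz^m$ preserves $B$ and exchanges $o$ with $go$. So the subgroup $H$ preserving $B$ and the set $\{o,go\}$ contains $H_0$ with index two. Since $H$ is torsion-free, $a>0$ and $H=\langle h\rangle$ is infinite cyclic, where we may assume that $h^2=z^a$. As $ho=go$, the letter $\lambda=(B,h)$ lies in the orbit of $\ell$, and $\lambda^{-1}z^a=(B,h^{-1}z^a)=\lambda$. The square of $x\mapsto x^{-1}z^a$ is $x\mapsto z^{-a}xz^a$, so the former map generates the stabiliser of $\lambda$. Assign type (IV$_a$).
\end{proof}

\subsection{Lifting group elements}
Let $\widehat G$ be the group generated by $\zeta$ and a symbol $[\ell]$ for each letter $\ell$, subject to
\[
[z\ell]=\zeta[\ell],\qquad[\ell z]=[\ell]\zeta,\qquad[\ell^{-1}]=[\ell]^{-1},\qquad[(B,1)]=1 .
\]
Sending $\zeta$ to $z$, and each $[\ell]$ to the value of $\ell$, defines a homomorphism $\pi\colon\widehat G\to G$.

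A \emph{frame} for an edge $a$ is an element $f\in G$ with $fo=a$. A step $(B,a,b)$, with frames $f$ for $a$ and $f'$ for $b$, determines the letter $(f^{-1}B,f^{-1}f')$. Consider a path with frames $f$ and $f'$ at its two ends. Choose frames at the intermediate edges, and multiply the symbols of the resulting letters. For the empty path take $\zeta^k$, where $f^{-1}f'=z^k$. We call the result the \emph{label} of the framed path. The relations of $\widehat G$ show that the label does not depend on the intermediate frames and is unaffected by free changes. It is also multiplicative under concatenation and invariant under translation by $G$, and $\pi$ sends it to $f^{-1}f'$.

For $g\in G$, let $\sigma(g)\in\widehat G$ be the label of $\gamma(o,go)$ with frames $1$ and $g$.

We single out two kinds of elements of $\ker\pi$, which we call \emph{relators}. A relator of the first kind is
\[
[\ell(\mu;s_1,p,s_2)]\,[\ell(\mu;s_2,p',s_3)]\,[\ell(\mu;s_1,pp',s_3)]^{-1},
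\]
where $s_1,s_2,s_3\in S_\mu$ and $p,p'\in P_\mu$. For the second kind, note that by Lemma \ref{lem:axes} there are finitely many orbits of steps $(A,a,b)$ as in (M2). Choose one step from each orbit, together with frames for $a$ and $b$. The two steps in (M2) then determine letters $\ell$ and $\ell'$ with the same value, and we take $[\ell][\ell']^{-1}$ as a relator. So there are finitely many relators of the second kind.

\begin{lemma}\label{lem:area}
For all $g,h\in G$, all $\mu$ and all $p\in P_\mu$, each of the elements
\[
\sigma(g)\sigma(h)\sigma(gh)^{-1}\qquad\text{and}\qquad\sigma(p)\,[\ell(\mu;1,p,1)]^{-1}
\]
is a product of at most $K$ conjugates of relators and their inverses.
\end{lemma}

\begin{proof}
A move multiplies the label of a path by a conjugate of a relator or of its inverse. For (M2) this follows from translation invariance. For (M1), write the block as $fB_\mu$ and the three edges as $fp_is_io$, with $p_i\in P_\mu$ and $s_i\in S_\mu$. With the frames $fp_is_i$, the three steps give a relator of the first kind in which $p=p_1^{-1}p_2$ and $p'=p_2^{-1}p_3$.

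Now $\sigma(g)\sigma(h)$ is the label of $\gamma(o,go)\gamma(go,gho)$ with frames $1$ and $gh$. Also, $[\ell(\mu;1,p,1)]$ is the label of the step $(B_\mu,o,po)$ with frames $1$ and $p$. The result follows from Lemma \ref{lem:thin}.
\end{proof}

\subsection{The algorithm}

\begin{proof}[Proof of Proposition \ref{prop:step}]
The following finite data depend only on $G$ and $\Omega$, and are built into the algorithm: the sets $S_\mu$, the integers $\kappa(\mu,s)$, $N$ and $K$, the elements $u_{\mu,s}$, the relators of the second kind, and a word for $\sigma(g)$ for each generator $g$ of $G$. The finitely many letters involved are stored in the form given by Lemma \ref{lem:codes}. We also use the algorithms for the groups $P_\mu$, with bases the $u_{\mu,s}$ and the elements of $\Omega\cap P_\mu$.

Let $\Sigma$ be a triangular system over $G$ with bases in $\Omega$ and integer unknowns $\mathbf n$. Steps 1 and 2 below involve finitely many choices, and the algorithm runs through all of them.

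\smallskip\noindent\textbf{Step 1: Lift the system.}
Take an unknown $\hat x$ for each group unknown $x$, and rewrite the conditions of $\Sigma$ as follows:
\[
\begin{array}{lcl}
xx'=x''&\text{becomes}&\hat x\hat x'(\hat x'')^{-1}=\prod_{i}v_iR_i^{\pm1}v_i^{-1},\\[3pt]
x=w^n,\ \ w\in P_\mu&\text{becomes}&\hat x\,[\ell(\mu;1,w^n,1)]^{-1}=\prod_{i}v_iR_i^{\pm1}v_i^{-1},\\[3pt]
x=g&\text{becomes}&\hat x=\sigma(g).
\end{array}
\]
Each product has at most $K$ factors and has its own new unknowns $v_i$. We choose the number of factors and the signs. For each $R_i$ we choose either a relator of the second kind, or the data $(\mu,s_1,s_2,s_3)$ of a relator of the first kind. In the latter case its entries $p,p'$ are new unknowns in $P_\mu$. List the occurrences of letters in the lifted system as $\ell_1,\dots,\ell_M$. They depend on the unknowns $p$, $p'$ and $\mathbf n$.

\smallskip\noindent\textbf{Step 2: Choose a model group.}
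Choose a model group $\Lambda$ with generators $\zeta,y_1,\dots,y_k$, where $k\leq M+2N+2$ and every parameter $a$ divides $N$. For each $i\leq k$, introduce an unknown letter
\[
\lambda_i=z^{e_i}\,\ell(\mu_i;s_i,q_i,s_i')\,z^{e_i'}.
\]
Here $\mu_i,s_i,s_i'$ are chosen, while $q_i\in P_{\mu_i}$ and $e_i,e_i'\in\Z$ are unknowns. For each $j\leq M$, choose an index $i(j)\leq k$ and a sign $\epsilon_j$, and introduce integer unknowns $m_j,m_j'$.

\smallskip\noindent\textbf{Step 3: Form two systems.}
Let $\Sigma_\Lambda$ be the exponential system over $\Lambda$ obtained from the lifted system by the substitution
\[
[\ell_j]\ \longmapsto\ \zeta^{m_j}y_{i(j)}^{\epsilon_j}\zeta^{m_j'} .
\]
Its group unknowns are the $\hat x$ and the $v_i$. Let $\Sigma_P$ say that each $\lambda_i$ satisfies the condition corresponding to the type of $y_i$, and that
\[
\ell_j=z^{m_j}\lambda_{i(j)}^{\epsilon_j}z^{m_j'}\qquad(1\leq j\leq M).
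\]
Condition (I) says that $\lambda_i$ equals $z^e\ell(\mu_i;s_i,1,s_i)z^{-e}$ for some integer $e$. So all the conditions in $\Sigma_P$ are equalities between letters. By Lemma \ref{lem:codes}, either the choices make $\Sigma_P$ inconsistent, or it amounts to linear equations together with exponential systems over the groups $P_\mu$. These systems and $\Sigma_\Lambda$ share only integer unknowns. By Proposition \ref{prop:model} and the semilinearity of the $P_\mu$, we can compute a Presburger formula for the set of $\mathbf n$ which extend to a common solution of $\Sigma_P$ and $\Sigma_\Lambda$. The algorithm outputs the union of these sets over all choices.

\smallskip
We show that this union is the exponent set of $\Sigma$. Suppose first that $\Sigma_P$ and $\Sigma_\Lambda$ have a common solution. The type conditions in $\Sigma_P$ give a homomorphism $\theta\colon\Lambda\to G$, sending $\zeta$ to $z$ and $y_i$ to the value of $\lambda_i$. It sends the word substituted for $[\ell_j]$ to the value of $\ell_j$. Hence it sends the words substituted for a relator, for $[\ell(\mu;1,w^n,1)]$ and for $\sigma(g)$ to $1$, $w^n$ and $g$ respectively. So the elements $\theta(\hat x)$ solve $\Sigma$, with the same $\mathbf n$.

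Conversely, take a solution of $\Sigma$ and put $\hat x=\sigma(x)$. By Lemma \ref{lem:area}, for suitable choices in Step 1 and suitable values of the $p$, $p'$ and $v_i$, the lifted system holds in $\widehat G$. Consider the $W$-orbits of the letters $\ell_1,\dots,\ell_M$. Add further orbits so that every type assigned in Lemma \ref{lem:types} is represented; there are at most $2N+2$ types. Let $\lambda_1,\dots,\lambda_k$ be the representatives of these orbits given by that lemma, and let $\Lambda$ be the model group in which $y_i$ has the type of $\lambda_i$. Writing each $\ell_j$ as $z^{m_j}\lambda_{i(j)}^{\epsilon_j}z^{m_j'}$ completes the choices in Step 2 and solves $\Sigma_P$.

Send $\lambda_i$ to $y_i$, and send the representative of each remaining orbit to any $y_i$ of the same type. By Lemma \ref{lem:types}(ii), this extends to a $W$-equivariant map from the set of all letters to $\Lambda$. By Lemma \ref{lem:types}(i), it sends every letter of value $1$ to $1$. It therefore respects the defining relations of $\widehat G$, and gives a homomorphism $\rho\colon\widehat G\to\Lambda$ with
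\[
\rho(\zeta)=\zeta,\qquad\rho([\ell_j])=\zeta^{m_j}y_{i(j)}^{\epsilon_j}\zeta^{m_j'}.
\]
The elements $\rho(\hat x)$ and $\rho(v_i)$ solve $\Sigma_\Lambda$, with the same values of the integer unknowns.
\end{proof}

\section{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We use induction on the rank of $F$. Lemma \ref{lem:base} covers ranks zero and one, so suppose that the rank is at least two.

Take $T$, $h$ and $\lambda$ from Theorem \ref{thm:GJLL}, and let $u\in F$ act hyperbolically on $T$. The translation length of $\phi^k(u)$ is $\lambda^k$ times that of $u$, and it is at most a constant multiple of the cyclically reduced length of $\phi^k(u)$. As $\phi$ is polynomially growing, $\lambda=1$. So $T$ is simplicial, and letting $t$ act as $h$ extends the action to $G=M_\phi$. Give $T$ the simplicial structure whose vertices are its branch points, subdivide to remove inversions, and collapse all but one $G$-orbit of edges. The action of $F$ on the resulting tree is still minimal and non-trivial, with trivial edge stabilisers and finite quotient. Hence $(\star)$ holds.

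Let $v$ be a vertex. Its stabiliser $F_v$ in $F$ is a proper free factor of $F$, so it has smaller rank. Since $F$ has finitely many orbits of vertices, $G_v=F_v\rtimes\langle g\rangle$ for some $g$ with $d:=\deg(g)>0$. For $u\in F_v$, the element $g^kug^{-k}$ is conjugate in $F$ to $\phi^{dk}(u)$. Cyclically reduced length in a free factor is comparable with cyclically reduced length in $F$. So conjugation by $g$ is a polynomially growing automorphism of $F_v$, and $G_v$ is semilinear by induction. Proposition \ref{prop:step} now shows that $G$ is semilinear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorem \ref{thm:RH}, the torsion-free group $M_\phi$ is hyperbolic relative to finitely many mapping tori of polynomially growing automorphisms. Each of these has decidable Diophantine problem by Theorem \ref{thm:B}. Hence so does $M_\phi$, by Theorem \ref{thm:Dah}.
\end{proof}

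\end{document}
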